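\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ga}[1]{\mathbb G_{a(#1)}}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Vect}{Vec}
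\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Id}{Idem}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\title{Odd-Dimensional Indecomposable Modules\\ for $2$-Groups are Invertible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent Let $G$ be a finite $2$-group and $k$ an algebraically closed field of characteristic $2$. We prove Benson's conjecture that, for every indecomposable $kG$-module $M$ of odd dimension, $M\otimes M^*$ is the direct sum of $k$ and indecomposable modules of dimension divisible by $4$. If $M$ is algebraic, then it has $2$-power order modulo summands of even dimension.

\section{Introduction}

Alperin \cite{alperin} called a module \emph{algebraic} when its tensor powers involve only finitely many indecomposable modules. Craven \cite{craven} showed that, in characteristic $2$, the simple modules of a group with abelian Sylow $2$-subgroups have this property. Most modules do not, and one would like to know what can be said about tensor products with no finiteness hypothesis. Benson and Carlson \cite{bc} proved that the indecomposable modules of even dimension span an ideal of the Green ring. On the strength of computer calculations, Benson \cite{benson} conjectured that for a $2$-group every other indecomposable module is invertible modulo this ideal, with error terms of dimension divisible by $4$. Our main theorem confirms this.

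\begin{thma}\label{main} Let $G$ be a finite $2$-group, and let $k$ be an algebraically closed field of characteristic $2$. If $M_1$ and $M_2$ are indecomposable $kG$-modules of odd dimension, then $M_1\otimes M_2$ is the direct sum of one indecomposable module of odd dimension and indecomposable modules of dimension divisible by $4$. The odd-dimensional indecomposable modules therefore form an abelian group, and this group has no non-trivial element of odd order.
\end{thma}

An odd-dimensional indecomposable module for an arbitrary finite group has an odd-dimensional source, which is algebraic if the module is. Hence we have the following.

\begin{cora} Let $M$ be an algebraic indecomposable module of odd dimension for any finite group over $k$, and let $S$ be a source of $M$. For some $n$, the module $S^{\otimes 2^n}$ is the direct sum of $k$ and indecomposable modules of even dimension.
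\end{cora}

The conjecture was known for groups whose modules can be listed, such as cyclic and dihedral groups (see \cite{archer,benson}). The best general result is that of Coulembier, Etingof and Ostrik \cite{ceo}: the odd-dimensional indecomposable modules multiply like the simple modules of a group scheme, which is an extension of a profinite group of odd order by a connected diagonalizable group. We have to show that the group of odd order is trivial. The functions on a finite group form a separable algebra, and we prove the following more general statement.

\begin{thma}\label{perm} Let $G$ be a finite $2$-group, let $k=\overline{\F}_2$, and let $\I$ be any tensor ideal of morphisms in $\Rep G$. Every separable commutative algebra in $(\Rep G)/\I$ is isomorphic to the algebra $k[X]$ of functions on a finite $G$-set $X$.
\end{thma}

For the stable module category this answers a question of Balmer in the case of $2$-groups; see \cite{balcar,mathew,np} for earlier cases. Theorem \ref{main} has no analogue for odd primes. For $C_p$ the Jordan block of size $p-1$ has order $2$, and if $p\geq5$ then the block of size $2$ is not invertible.

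To prove Theorem \ref{perm} we lift the algebra one step at a time. Each step takes place in an abelian tensor category attached to an indecomposable module, and consists of lifting from its stable category. These abelian categories are built in the manner of Benson, Etingof and Ostrik \cite{beo}. Proposition \ref{weyl} adapts the proof that stratified bundles on a projective line are trivial \cite{gieseker}, and Section \ref{schemes} adapts Quillen's conical contractions \cite{quillen}. Lemma \ref{ver4} uses the fourth-power functors of Coulembier and Flake \cite{cf}. For finite tensor categories, fibre functors are now known to exist in general \cite{cf2,openai}, but our categories need not be finite.

\section{Preliminaries}

For fixed $G$ and fixed dimensions and orders, the assertions of Theorem \ref{main} are first-order statements about $k$. We may therefore take $k=\overline{\F}_2$ from now on.

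A \emph{tensor category} is a $k$-linear abelian rigid symmetric monoidal category with objects of finite length and $\End(\one)=k$. We always assume that it has enough projectives (which are then also injective), and that it has moderate growth: the length of $X^{\otimes n}$ grows at most exponentially. Both properties pass to tensor subcategories. A \emph{tensor functor} is additive and symmetric monoidal, but need not be exact. Since tensoring with a projective splits exact sequences, a tensor functor between tensor categories that is non-zero on some projective is exact.

Write $\Nm X$ for $X\otimes X$ with the action of the flip $\sigma$, and put
\[ \Lambda^2X=\im(1+\sigma),\qquad \Fr X=\ker(1+\sigma)/\im(1+\sigma).\]
Then $\Fr$ is a semilinear tensor functor that takes short exact sequences to periodic long exact sequences. It is either exact or zero on all projectives.

\begin{thm}[Coulembier--Etingof--Ostrik \cite{ceo}]\label{tann} If $\Fr$ is exact on $\A$, then $\A\simeq\Rep Q$ for an affine group scheme $Q$.
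\end{thm}

If $\A$ is finitely generated then $Q$ is of finite type. As it has projective modules, $Q_{\rm red}^0$ is then a torus \cite{donkin}. We call $\A$ \emph{toral} if $\A\simeq\Rep Q$ with $Q^0$ diagonalizable. A connected group scheme is diagonalizable if and only if it is linearly reductive, and if and only if its Lie algebra has no non-zero element of square zero \cite[IV.3]{dg}.

Let $\St\A$ be the stable $\infty$-category of the ind-completion $\Ind\A$, and $\st\A$ its subcategory of compact objects. We write $\pi^*X$ for the graded morphisms from $\one$ to $X$. A thick tensor ideal $\K$ of $\st\A$ defines a \emph{finite localization} $L$. This is tensoring with a filtered colimit of objects $F_\alpha$, where $\one\to F_\alpha$ has cone in $\K$. If $\K$ is generated by a commutative algebra $O\in\A$, then the completion $X^\wedge$ is the totalization of $X\otimes O^{\otimes(\bullet+1)}$, and $X$ is the pullback of $LX\to L(X^\wedge)\leftarrow X^\wedge$ \cite{mnn}.

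By a \emph{separable algebra} we mean a dualizable commutative algebra $(B,m,u)$ having a map $e:\one\to B\otimes B$ with $me=u$ and $(m\otimes1)(1\otimes e)=(1\otimes m)(e\otimes1)$. Its derivations vanish. The locus on which two algebra maps from $B$ agree is cut out by an idempotent of the target, compatibly with tensor functors. In particular infinitesimal groups act trivially on $B$. We write $\Id B$ for the set of idempotents in $\pi^0B$.

\begin{thm}[Ramzi \cite{ramzi}]\label{ramzi} A separable algebra in the homotopy category of a stably symmetric monoidal $\infty$-category has a unique $E_\infty$-structure. The space of $E_\infty$-maps from it to any $E_\infty$-algebra is discrete, and is the set of algebra maps in the homotopy category.
\end{thm}

\begin{lem}\label{basic}\leavevmode
\begin{enumerate}
\item[(i)] $\Id$ preserves limits of $E_\infty$-algebras. If $I$ is a nilpotent ideal of a commutative algebra $O\in\A$, then $\Id(B\otimes O)\to\Id(B\otimes O/I)$ is injective.
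\item[(ii)] An exact tensor functor of stable categories that is bijective on $\Id B$ for all separable $B$ is fully faithful on separable algebras.
\item[(iii)] If $E$ is a separable algebra in $\A$, then $\Fr E\cong E$. If $\A$ is not toral, then $E$ has no projective summand.
\end{enumerate}
\end{lem}
\begin{proof} (i) Idempotents are algebra maps from $\one\times\one$. The $n$th power of an element that comes from $B\otimes I$ comes from $B\otimes I^n$.

(ii) An algebra map $B\to B'$ is the same as an idempotent $f$ of $B\otimes B'$ for which $B'\to B''=f(B\otimes B')$ is invertible. Suppose that this map becomes invertible under the functor. The functor kills no non-zero separable algebra, so the kernel of $B''\otimes_{B'}B''\to B''$ is zero. Thus $B''$ is a dualizable idempotent $B'$-algebra, and so a direct factor of $B'$. Its complement is killed, and so is zero.

(iii) The algebra $\Nm E$ is the product of $E$ and a factor on which $\sigma$ acts freely. Since $\sigma$ is trivial on $\Fr E$, multiplication induces $\Fr E\cong E$. If $\A=\Rep Q$, then $Q^0$ acts trivially on $E$, which gives the second claim. Otherwise $\Fr$ kills projectives, so a map $\one\to E\otimes E\cong E\otimes E^*$ that factors through a projective has square zero. But $\Hom(\one,E\otimes E)$ is reduced, being the endomorphism ring of the unit in the rigid abelian category of $E\otimes E$-modules.
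\end{proof}

Moderate growth will be used in the following form.

\begin{lem}\label{pi} For each $Y\in\A$ there is an $n$ with the following property. Given a tensor functor from $\A$ to a tensor-triangulated category, and a morphism $h$ there such that a direct sum of $n$ shifts of $h$ factors through the image of $Y$, we have $h^{\otimes n}=0$.
\end{lem}
\begin{proof} For large $n$ we have $n!>\dim\End(Y^{\otimes n})$, so some non-zero $a\in kS_n$ kills $Y^{\otimes n}$. It therefore kills $(h_1\oplus\dots\oplus h_n)^{\otimes n}$, where the $h_i$ are the shifts. Restrict to $h_1\otimes\dots\otimes h_n$. Different permutations map it into different summands of the target, so it is zero.
\end{proof}

We next consider central subgroups. Let $Z$ be $C_2$ or $\alpha_2$, so that $H^*(Z,k)=k[w]$ with $w$ of degree $1$. Suppose that $Z$ acts on the identity tensor functor of a tensor category $\A'$. Let $d$ be the resulting natural endomorphism of square zero, which is $1+\sigma$ for $C_2=\langle\sigma\rangle$ and a derivation for $\alpha_2$. We assume that $\one$ has a self-extension $U$ on which $d\neq0$, and call its class $t$. Let $\A$ be the subcategory on which $d=0$. Then $DX=\ker d/\im d$ is a homological tensor functor $\St\A'\to\Ind\A$.

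The projectives of $\A'$ are the summands of the objects $U\otimes P$ with $P$ projective in $\A$. So for $M\in\A$, a map $M\to X$ factors through a projective exactly when it is a composite $M\to P\to dX$. This gives an exact sequence
\begin{equation}\label{seq} 0\to\sHom_{\A}(M,dX)\to\sHom_{\A'}(M,X)\to\Hom(M,DX)\to\Ext^1_{\A}(M,dX).\end{equation}

Let $\T$ be a finite localization of $\St\A'$, and $B$ a separable algebra in $\T$ on which $d=0$. (This condition is automatic for $\alpha_2$.) The action of $Z$ gives an exact tensor functor from $\T$ to the $\infty$-category of representations of $Z$ in $\T$, and on $D^b(\A)$ this functor is the trivial action. By Theorem \ref{ramzi}, the action on the algebra $B$ has a unique trivialization. For $M\in\A$ and $F\in\Ind\A$, the functor therefore induces a map
\[ \tau=\sum_j\partial_jw^j:\ H^*(M)\to H^*(M)[[w]],\qquad H^*(M)=\Hom^*_{\T}(M,B\otimes F).\]
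It is natural for morphisms in $D^b(\A)$ and compatible with products. We have $\partial_0=1$ and $\tau(tx)=(t+w)\tau(x)$. Uniqueness of the trivialization for $Z\times Z$ gives $\partial_i\partial_j=\binom{i+j}{i}\partial_{i+j}$.

\begin{prop}\label{weyl} Suppose that $D$ kills the ideal defining $\T$, and let $X\in\Ind\A'$ represent the local object $B\otimes F$. Suppose that, in $\St\A$, the object $dX$ is a summand of $LY$ for some $Y\in\A$ and some finite localization $L$. Then $X\cong DB\otimes F$ in $\St\A'$, and $D:H^0(M)\to\Hom(M,DB\otimes F)$ is bijective for all $M\in\A$.

In particular, a separable algebra $B$ in $\st\A'$ on which $d=0$ is isomorphic to the separable algebra $DB$ of $\A$.
\end{prop}
\begin{proof} Let $q>1$ be a power of $2$. The operators $t^i\partial_j$ with $j<q$ span the matrix algebra $\End_{k[t^q]}k[t]$. Hence $H^*=\bigoplus_{j<q}t^jH_q^*$, where $H_q^*$ is the common kernel of $\partial_1,\dots,\partial_{q-1}$, and $H_q^*$ is a cohomological functor of $M$.

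Let $P$ be projective in $\A$. As $U\otimes P$ is projective, $t$ is invertible on $H^*(P)$. By \eqref{seq}, $H^0(P)=\Hom(P,DB\otimes F)$. If $F=\one$, then $\tau$ is given on these groups by an algebra map $DB\to DB[[w/t]]$. The first non-zero higher coefficient would be a derivation of $DB$, so there is none. The same follows for any $F$, by moving its finite subobjects into $P$. Thus $H^i_q(P)=0$ unless $q$ divides $i$.

Take $0\to\Omega M\to P\to M\to0$. By \eqref{seq}, $\sHom(M,dX)$ is the kernel of $H^0(M)\to H^0(P)$. The long exact sequence for $H_q^*$ now gives natural isomorphisms
\[ \sHom(M,dX)\cong H_q^{-1}(\Omega M)\oplus\bigoplus_{0<j<q}H_q^{-j}(M)\cong\bigoplus_{0\leq j<q}H_q^{-1}(\Omega^{1-j}M).\]
The object $dX$ is compact in $L\St\A$, so by Yoneda's lemma it is a sum of $q$ shifts of a single object. For large $q$ that object is tensor-nilpotent by Lemma \ref{pi}, and so is zero, as it is dualizable. Thus $dX$ is injective, and $X$ is the sum of $U\otimes dX$ and an object killed by $d$. The rest follows from \eqref{seq}.
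\end{proof}

We can now state the result on which the induction rests.

\begin{thm}\label{stable} Let $\A$ be a finitely generated tensor category. If $\A=\Rep Q$ is toral, assume that $Q/Q^0$ is a $2$-group. Then every separable algebra in $\st\A$ is isomorphic to the image of a separable algebra in $\A$.
\end{thm}

We prove this for $\A=\Rep Q$ in the next section, and postpone the other case to Section \ref{nonexact}.

\section{Group Schemes}\label{schemes}

Let $Q$ be a finite group scheme. Its cohomology is finitely generated \cite{fs}. The thick tensor ideals of its stable category are classified by their supports in $\operatorname{Proj}H^*(Q,k)$, and projectivity is detected on the subgroups $\Ga s\times E$ with $E$ elementary abelian \cite{bikp}.

Suppose that $Q$ is infinitesimal of height at most $r$. By \cite{sfb}, $\operatorname{Proj}H^*(Q,k)$ is universally homeomorphic to the projective variety $X(Q)$ of non-trivial homomorphisms $\Ga r\to Q$, taken up to scaling of the source. This variety is connected, since $k$ is indecomposable. It contains the variety $X(\g)\subseteq\PP(\g)$ of square-zero elements of the Lie algebra $\g$.

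\begin{lem}\label{simply} If $Q$ is infinitesimal and not diagonalizable, then every finite \'etale cover of $X(Q)$ is trivial.
\end{lem}
\begin{proof} We use two consequences of proper base change for a proper surjection $f$. If the fibres are connected, then a cover that $f$ trivializes is trivial. If they are also simply connected, then every cover of the source is pulled back along $f$.

Suppose first that $Q$ has a central subgroup $\alpha_2$. Embed the homomorphisms $\Ga r\to Q$ in $(kQ)^r$, using the images of the standard generators of the group algebra, which have weights $1,2,\dots,2^{r-1}$. Multiplying by homomorphisms into $\alpha_2$ translates the last coordinate along a fixed line. As the weights are powers of $2$, the variety $X(Q)$ is universally homeomorphic to a projective cone. This is simply connected, being a point or a $\PP^1$-bundle with a section contracted.

Next we treat $X(\g)$, by induction on $\dim\g$. If the centre $\mathfrak z$ has a non-zero element of square zero, then $X(\g)$ is a cone. Otherwise squaring is bijective on $\mathfrak z$, and $X(\g)\to X(\g/\mathfrak z)$ is a universal homeomorphism. So let $\mathfrak z=0$. If $\dim\g\leq3$, then $X(\g)$ is a linear space or a connected closed subset of a plane conic, and we are done. Otherwise consider the pairs $(x,y)\in X(\g)\times\PP(\g)$ with $[x,y]=0$, and let $\Delta$ be their image in $\PP(\g)$. The fibre over $y\in\Delta$ is $X(C_\g(y))$, which is simply connected by induction. Using the section $x\mapsto(x,x)$, we see that every cover of $X(\g)$ extends to $\Delta$. This suffices if $\Delta=\PP(\g)$.

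If $y\notin\Delta$, then $C_\g(y)$ is a torus containing $y$, and so is the generalized kernel of $\operatorname{ad}y$. Let $c$ be its dimension. Some element of this torus has $c$ linearly independent iterated squares, and hence so does a generic element of $\g$. Thus $c$ is the least dimension of a generalized kernel. The set where that dimension exceeds $c$ is a hypersurface, defined by a coefficient of the characteristic polynomial, and it lies between $X(\g)$ and $\Delta$. It is simply connected by the Lefschetz theorem \cite[XII]{sga2}, so the cover of $X(\g)$ is trivial.

Finally, let $I\subseteq X(Q)\times X(\g)$ consist of the commuting pairs $(\nu,x)$. Let $J\subseteq I\times X(Q)$ consist of the triples $(\nu,x,\mu)$ such that $\mu$ commutes with both $\nu$ and $x$. The fibres of $J\to I$ are simply connected by the first case, and there are sections $\mu=\nu$ and $\mu=x$. Hence the two pullbacks to $I$ of a cover of $X(Q)$ are isomorphic, and one of them is trivial. The map $(\nu,x)\mapsto\nu$ is surjective with connected fibres, so the cover is trivial.
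\end{proof}

In the rest of this section $B$ is a separable algebra in the stable category of $Q$.

\begin{lem}\label{inf} If $Q$ is infinitesimal, then $B$ is a product of copies of $\one$.
\end{lem}
\begin{proof} The rings $\pi^0(B[\zeta^{-1}])$, for homogeneous $\zeta$ of positive degree, form a coherent sheaf of algebras on $\operatorname{Proj}H^*(Q,k)$. By the Artin--Rees lemma, its completion at a closed point $x$ is $\pi^0$ of the completion of $B$ at $x$.

The point $x$ comes from a subgroup $H\cong\Ga s$, and so lies in the support of $O=k[Q/H]$. By Proposition \ref{weyl}, $B|_H\cong\one^n$ for some $n$. The kernel of $O\otimes O\to O$ is nilpotent, so $\Id B^\wedge=\Id(B\otimes O)=\Id(B|_H)$ by Lemma \ref{basic}(i). Hence $B^\wedge\cong(\one^\wedge)^n$, and the sheaf is finite \'etale.

By Lemma \ref{simply} the sheaf is split. Its idempotents glue over a finite affine cover, by Lemma \ref{basic}(i). They decompose $B$ into factors $B_i$ for which $\one\to B_i$ is invertible at every closed point, and so invertible.
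\end{proof}

\begin{lem}\label{product} If $Q=Q^0\times E$ is finite, with $E$ elementary abelian, then $B\cong k[X]$ for an $E$-set $X$.
\end{lem}
\begin{proof} The central subgroup $E$ acts on $B$ by algebra automorphisms. Proposition \ref{weyl} deals with the factor on which any given involution acts trivially. So we may assume that $E$ acts freely.

Suppose that $Q^0$ is not diagonalizable. By Lemma \ref{inf}, $B|_{Q^0}=k[X]$ for a free $E$-set $X$. A choice of orbit representatives gives, by adjunction, an algebra map $B\to k[X]$ that is invertible on $Q^0$. On a subgroup $\Ga s\times E$ with $s\geq1$, the algebra $B$ is a permutation algebra by Proposition \ref{weyl}, so the map is invertible there. These subgroups detect projectivity.

Suppose that $Q^0$ is diagonalizable. It is then central and acts trivially on $B$, so we may take $Q=E$. The kernel of $H^*(E,k)\to\pi^*B$ defines the support of $B$. By Theorem \ref{ramzi} this kernel is closed under power operations. It is therefore defined over $\F_2$ and closed under the Steenrod squares, and by Serre's theorem \cite{serre} the support is a union of rational subspaces. But an involution $c$ acts both freely and trivially on $B|_{\langle c\rangle}$, so the support has no rational point. Thus $B=0$.
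\end{proof}

\begin{prop}\label{groups} Theorem \ref{stable} holds for $\A=\Rep Q$.
\end{prop}
\begin{proof} Suppose first that $Q=Q^0\rtimes\Gamma$ is finite, with $\Gamma$ a $2$-group. For elementary abelian $E\leq\Gamma$, put $C_E=C_{Q^0}(E)$ and $H_E=C_E\times E$. By Lemma \ref{product}, $B|_{H_E}\cong k[X_E]$.

It suffices to find a $\Gamma$-set $X$ and isomorphisms $\phi_E:B|_{H_E}\cong k[X]$ that are compatible with conjugation and agree on intersections. Indeed, the $H_E$ detect projectivity, so every object is complete for $O=\prod_Ek[Q/H_E]$. The scheme $Q/H_E\times Q/H_{E'}$ is a nilpotent thickening of a disjoint union of orbits $Q/(H_E\cap{}^gH_{E'})$ with $g\in\Gamma$. By Lemma \ref{basic}(i) the graphs of the $\phi_E$ then glue to an idempotent of $B\otimes k[X]$, which is the graph of an isomorphism.

\smallskip\noindent\emph{The case where $Q^0$ is not diagonalizable.} We claim that no $C_E$ is diagonalizable. By induction it is enough to take an involution $c$ of a restricted Lie algebra $\g$ such that $\g^c$ is a torus, and to show that $x^{[2]}=0$ implies $x=0$. The element $y=x+cx$ is semisimple, so it lies in the restricted subalgebra generated by $y^{[2]}=[x,cx]$. This subalgebra commutes with $x$. Hence $y^{[2]}=[x,y]=0$, so $y=0$. Thus $x\in\g^c$ and $x=0$.

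Write $B|_{Q^0}=k[X]$, which defines a $\Gamma$-set $X$. By the claim, there is a unique $\phi_E$ that extends this identification on $C_E$. If $E''=E\cap E'$, then $\phi_E$ and $\phi_{E''}$ agree on $C_E\times E''$ for the same reason, and this group contains $H_E\cap H_{E'}$.

\smallskip\noindent\emph{The case where $Q^0$ is diagonalizable.} Now free orbits vanish, and idempotents of permutation algebras are detected on involutions. For an involution $c$ let $X_c$ be the set of primitive idempotents of $B|_{\langle c\rangle}$, so that $X_c=(X_E)^c$ for $c\in E$. Form a graph on the pairs $(c,\xi)$ with $\xi\in X_c$. Join $(c,\xi)$ to $(c',\xi')$ if $c$ and $c'$ are distinct and commute, and $\xi=\xi'$ in $X_{\langle c,c'\rangle}$. Let $X$ be the set of components. We need only show that each $X_c\to X^c$ is bijective.

Let $S$ be the stabilizer of a component. Suppose that an involution $z$ fixes a vertex $(c,\xi)$, and commutes with $c'$ for a neighbour $(c',\xi')$. Working in $X_{\langle c,c',z\rangle}$, we see that $z$ fixes the neighbour, and that both determine the same vertex $(z,\eta)$.

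Let $N$ be maximal among the normal subgroups of $S$ that act freely on the component. Then $N\neq S$, and by maximality some vertex is fixed by an element $z$ whose image in $S/N$ is a central involution. Vertex stabilizers embed in $S/N$, so $z$ is an involution that is central in the stabilizer of each vertex it fixes. By the previous paragraph it fixes the whole component. So the kernel of the action is non-trivial, and we may choose $z$ in it to be central in $S$. Then one vertex $(z,\eta)$ is adjacent to all others. It is the only vertex with first entry $z$, so $S$ fixes it. Hence each involution of $S$ is the first entry of exactly one vertex of the component, as required.

\smallskip\noindent\emph{General $Q$.} Suppose that $\Gamma=Q/Q^0$ is a $2$-group. As $Q^0(k)$ is uniquely $2$-divisible, $Q=Q^0\rtimes\Gamma$. Let $Q'=Q_m\rtimes\Gamma$, where $Q_m$ is a Frobenius kernel. For large $m$ the indecomposable summands of $B$ keep their endomorphism rings on restriction to $Q'$. Also $Q^0/Q_m$ is a torus, so $H^1(Q,M)$ is a summand of $H^1(Q',M)$ whenever $M$ is $Q_m$-projective. Thus $Q'$ detects projectivity. By the finite case, $Q_m$ acts trivially on the non-projective summands of $B$ for all large $m$, and hence so does $Q^0$. For arbitrary $\Gamma$ the same follows by inducing from the preimage of a Sylow $2$-subgroup.

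In the toral case $B$ now lies in the stable category of $\Gamma$, which we have treated. Otherwise no non-zero map between $\Gamma$-modules factors through a projective $Q$-module, so the axioms for $B$ already hold in $\Rep Q$.
\end{proof}

\section{The Induction}

Let $G$ be a finite $2$-group. Let $\C$ be a full subcategory of $\Rep G$ that contains $k$ and is closed under sums, summands, tensor products and duals. Write $[N]$ for the tensor ideal generated by the identity of $N$. For indecomposable modules write $S'\leq S$ if $1_{S'}\in[S]$, that is, if $S'$ is a summand of some $S\otimes X$.

\begin{prop}\label{cell} Let $S\in\C$ be indecomposable. There are a tensor category $\A_S$ and a tensor functor $\Phi_S:\C\to\A_S$ whose kernel is the largest tensor ideal not containing $1_S$. The projectives of $\A_S$ are the images of the summands of the modules $S\otimes X$, and $\Phi_S$ is surjective on morphisms to and from these summands.
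\end{prop}
\begin{proof} The largest ideal exists because $\End(S)$ is local, and we work modulo it. Every non-zero $g:\one\to X$ then generates an ideal containing $1_S$, which means that $g\otimes1_S$ has a left inverse.

We claim that $f\otimes1_S$ is split for every $f:X\to Y$. Choose $n$ minimal such that $af^{\otimes n}=0$ for some non-zero $a\in kS_n$; it exists by counting dimensions. We may write $a=a'+a''$, where $0\neq a'\in kS_{n-1}$ and no permutation in $a''$ fixes $n$. By minimality $a'f^{\otimes(n-1)}$ gives a non-zero map $g:\one\to(Y\otimes X^*)^{\otimes(n-1)}$. Contract the first $n-1$ inputs and outputs of $af^{\otimes n}\otimes1_S$ with a left inverse of $g\otimes1_S$. The term $a'$ gives $f\otimes1_S$. In every other term the last input and the last output pass through different copies of $f$. Hence $f\otimes1_S=(f\otimes1_S)h(f\otimes1_S)$ for some $h$, as claimed.

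Let $\mathcal P$ be the category of summands of the modules $S\otimes X$. Consider the linear functors $\mathcal P^{\rm op}\to\Vect$ under Day convolution, and put $\Phi_SX=\Hom(-,X)$. Then $\Phi_SX\otimes M=M(X^*\otimes-)$, since both sides preserve colimits in $M$ and agree on representables. So $\Phi_S$ is monoidal, and tensoring with $\Phi_SS$ is exact and faithful.

By the claim, tensoring with $\Phi_SS$ turns finitely generated subobjects of $\Phi_SX$ into summands of $\Phi_S(X\otimes S)$. Hence $\Phi_SX$ has length at most $\dim(X\otimes S)$, and the unit is simple. Let $\A_S$ consist of the functors of finite length. Each is a cokernel of a map of rigid objects, and is flat, since it becomes representable on tensoring with $\Phi_SS$. So $\A_S$ is rigid. The rest is Yoneda's lemma and duality.
\end{proof}

From now on let $\C$ be generated by a self-dual module $V$ that has $k$ as a summand, so that each $\A_S$ is finitely generated. Call $S$ toral if $\A_S=\Rep Q$ is, and then put $\Gamma_S=Q/Q^0$ and $\delta(S)=\dim\Phi_SV$. We have
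\begin{equation}\label{delta} \delta(S)<\delta(S')\leq\dim V\qquad\text{if $S'<S$ are both toral.}\end{equation}
To see this, note that the dimension of a vector space is determined by which antisymmetrizers vanish on its tensor powers. Since $\ker\Phi_{S'}\subseteq\ker\Phi_S$, we get $\dim\Phi_SX\leq\dim\Phi_{S'}X\leq\dim X$ for all $X$. Now write $V^{\otimes n}=X\oplus S'$ and use $\Phi_SS'=0$.

A \emph{structure} is a tuple $\beta=(B,m,u,e)$ in $\C$ of the same shape as a separable algebra, with no axioms imposed. Let $\I(\beta)$ be the tensor ideal generated by the failures of the axioms. It is generated by its intersection with a finite-dimensional space that depends only on $B$. So, for fixed $B$, these ideals satisfy the descending chain condition.

\begin{lem}\label{newton} The maps $m$, $u$ and $e$ can be changed by elements of $\I(\beta)$ so that the new structure has ideal $[N]$ for some module $N$.
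\end{lem}
\begin{proof} Put $\I=\I(\beta)$. We first make the axioms hold modulo $\I^2$, in the usual way. The associator is a Hochschild cocycle with values in $\I/\I^2$. The map $e$ contracts that complex, so $m$ can be made associative. Lifting $u$ to an idempotent gives a unit. The commutator is a derivation, and so is zero. Lift $e$ to an idempotent; then $me=u$, and $b\mapsto(b\otimes1+1\otimes b)e$ is a derivation, and so is zero.

By the chain condition, repeating this leads to $\I=\I^2$. By duality $\I$ is generated by one map $f:\one\to X$. So $f=g(f\otimes f)=hf$ for some $g$, where $h=g(f\otimes1_X)\in\I$. Let $N$ be the Fitting summand of $X$ on which $h$ is invertible. Then $1_N\in\I$, and $f$ factors through $N$.
\end{proof}

\begin{lem}\label{lift} Suppose that $\Gamma_S$ is a $2$-group for every toral $S$ with $1_S\in\I(\beta)$. Then $\beta$ is isomorphic modulo $\I(\beta)$ to a permutation algebra.
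\end{lem}
\begin{proof} By Lemma \ref{newton} we may assume that $\I(\beta)=[N]$. If $N=0$, then $\beta$ is a separable algebra in $\Rep G$, and so a permutation algebra. Otherwise let $S$ be a maximal indecomposable summand of $N$. Every summand of $N$ becomes zero or projective in $\A_S$, so $\Phi_S\beta$ is a separable algebra in $\st\A_S$. By Theorem \ref{stable} it is stably isomorphic to a separable algebra $E\in\A_S$.

By Proposition \ref{cell}, the projective summands of $\Phi_SB$ come from summands of $B$ equivalent to $S$. After adding or removing such summands, we may lift the stable isomorphism to an isomorphism of objects $\Phi_SB\cong E$. If $S$ is not toral, then nothing is added, by Lemma \ref{basic}(iii). The two sets of structure maps differ by maps through projectives, and these come from $[S]$. Correct $m$, $u$ and $e$ accordingly, and apply Lemma \ref{newton}. The new structure is isomorphic to $\beta$ modulo $[N]$. Its ideal lies in $[N]$ and does not contain $1_S$. We call this \emph{removing} $S$.

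It remains to reach $N=0$. Remove non-toral maximal summands for as long as there are any. This stops, because $B$ can only lose summands, and the chain condition applies once $B$ is fixed. Now there are finitely many maximal summands, all toral. Remove each of them in turn, unless it has already left the ideal, and begin again. Every toral module left in the ideal lies strictly below one of these. By \eqref{delta} there are at most $\dim V$ such rounds.
\end{proof}

\begin{lem}\label{two} For every toral $S$, the group $\Gamma_S$ is a $2$-group.
\end{lem}
\begin{proof} By \eqref{delta} we may assume the result for all toral $S'<S$. The algebra of functions on $\Gamma_S$ is projective in $\A_S$. So it is $\Phi_S\beta$ for a structure $\beta$ on a summand of some $S\otimes X$. Then $\I(\beta)\subseteq[S]\cap\ker\Phi_S$, and Lemma \ref{lift} shows that the algebra is $\Phi_Sk[G/H]$ for some subgroup $H$.

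Choose a chain from $H$ to $G$ with all indices $2$. The corresponding algebras $R'\subset R$ satisfy $R\otimes_{R'}R\cong R\times R$, and $\Phi_S$ preserves this. So the regular $\Gamma_S$-set maps to a point by a sequence of equivariant maps with fibres of size at most $2$.
\end{proof}

Theorem \ref{perm} follows from Lemmas \ref{lift} and \ref{two}, on taking $V=k\oplus B\oplus B^*$.

Now take $S=k$. Every object of $\A_k$ is projective, and $\Phi_k$ is the semisimplification. It kills the even-dimensional indecomposable modules \cite{bc}, and sends the others to pairwise non-isomorphic simple objects. By Theorem \ref{tann}, $\A_k=\Rep Q$ with $Q$ linearly reductive. So $Q^0$ is diagonalizable and $\Gamma_k$ has odd order, whence $\Gamma_k=1$ by Lemma \ref{two}. The simple objects are thus the characters of a connected diagonalizable group, and these form a group without odd torsion. Since $V$ is arbitrary, we have proved Theorem \ref{main} with `even' in place of `divisible by $4$'.

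\section{Divisibility by Four}

Let $G'=G\times\langle\sigma\rangle$ with $\sigma$ of order $2$, and put $d=1+\sigma$. For an endomorphism $f$ of a $kG'$-module $X$, let $s(f)$ be its trace on $dX$. Over $\langle\sigma\rangle$, the map $f$ lifts to an endomorphism $\tilde f$ of a permutation lattice over the Witt vectors. If $X$ is $\sigma$-free, put $T(f)=\frac12\tr\tilde f$, read modulo $2$. Then $T$ is a trace on $\sigma$-free modules, it is compatible with partial traces over any second tensor factor, and $s(f)=T(fd)$. For $f\in\End(X\otimes Y)$, with $X$ and $Y$ arbitrary, the partial traces satisfy
\begin{equation}\label{leibniz} s(f(\sigma\otimes1))=s(\tr_Xf)+s(\tr_Yf).\end{equation}
It suffices to check this for indecomposable $\langle\sigma\rangle$-modules. It is clear if one of them is trivial. If both are free, then both sides equal $\frac12\tr(\tilde f(\sigma\otimes1+1\otimes\sigma))$.

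\begin{lem}\label{induced} Let $S$ be an indecomposable $kG'$-module with $s(1_S)=1$, such that $1_S$ lies in the tensor ideal generated by the maps $d$. Then $S$ is induced from an odd-dimensional module for a subgroup $H$ of index $2$ with $\sigma\notin H$.
\end{lem}
\begin{proof} Take $\C=\Rep G'$, and let $S'$ be the module equivalent to $S$ for which $U=\Phi_SS'$ is the projective cover of $\one$. The tensor functor $\ker d/\im d$ kills $d$, both in $\C$ and in $\A_S$. So it kills $S$, $S'$ and $U$.

Let $f:X\to S'$, and suppose that $\Phi_S(df)\neq0$. Then $1_S=a(df\otimes1_Y)b$ for some $Y$, $a$ and $b$. Putting $c=\tr_Y(bda)$, we get
\[ 1=s(1_S)=T(da(df\otimes1_Y)b)=T(dfc)=s(fc).\]
Hence $f$ is a split epimorphism, and $s(1_{S'})=1$. This applies to $f=1_{S'}$. It also shows that $d$ kills the radical of $U$, so $U$ is a self-extension of $\one$.

By Etingof and Gelaki \cite{eg}, the subcategory generated by $U$ consists of the modules for a two-dimensional Hopf algebra, with braiding twisted by a primitive element. The Hopf algebra contains the group-like element $\sigma\neq1$, so it is $kC_2$, whose only primitive element is zero. Thus $U$ is a separable algebra. Its structure maps come from $\C$, so $U\cong\Phi_Sk[G'/H]$ for some $H$, by Theorem \ref{perm}. As $U$ is projective, $S'\cong k[G'/H]$. This module is $\sigma$-free with $s(1_{S'})=1$, so $\sigma\notin H$ and $H$ has index $2$. Finally $S\leq S'$, so $S$ is induced from $H$ by Green's indecomposability theorem, and the inducing module has dimension $\dim dS$.
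\end{proof}

Let $M_1$ and $M_2$ be as in Theorem \ref{main}. Suppose that $e$ is a projection of $M_1\otimes M_2$ onto an indecomposable summand $W$ with $\dim W\equiv2\pmod 4$. Put $X_i=\Nm M_i$ and $f=\Nm e$, so that $s(f)=\dim\Lambda^2W=1$. The partial traces of $e$ have trace zero, and so are nilpotent. Hence so are those of $f$. Applying \eqref{leibniz} to $f(\sigma\otimes1)$ gives $s(h)=1$, where $h=\tr_{X_1}(f(d\otimes1))$.

Since $s$ is a trace that vanishes on nilpotent maps, $X_2$ has an indecomposable summand $S$ with $s(1_S)=1$ such that $1_S$ lies in the ideal generated by $h$. Take $H$ from Lemma \ref{induced}. Then $S|_H$ is the sum of two odd-dimensional modules swapped by $\sigma$, so $\sigma$ acts non-trivially on the semisimplification of $X_2|_H$. Also $1_S\in[\Nm W]$, and $W\otimes W$ has no odd-dimensional summand, so $H\neq G$. Thus $G_0=G\cap H$ has index $2$ in $G$. Choose $g\in G\setminus G_0$.

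Let $A$ be the endomorphism algebra of $M_2|_{G_0}$ in the semisimplification. For $b\in\End_{G_0}(M_2)$, the map $b+b^g\in\End_G(M_2)$ has trace zero, and so is nilpotent. This forces $g$ to act trivially on $A$. (A non-trivial involution of $A$ either swaps two blocks or acts on one by conjugation, and in both cases some non-zero idempotent has the form $b+b^g$.)

The map $\nu(b)=b\otimes b^g$ takes values in $\End_H(X_2)$ and is additive up to transfers. It induces a ring homomorphism from $A$ to the endomorphism algebra of $X_2|_H$ in the semisimplification, and there $\sigma\nu(b)\sigma=\nu(b^g)=\nu(b)$. If $b$ is a primitive idempotent, then the image of $\nu(b)$ restricts to $G_0$ as a tensor product of two indecomposable modules. By the last section, it becomes simple or zero. So $X_2|_H$ becomes a direct sum of simple objects, each preserved by $\sigma$, and $\sigma$ acts trivially. This contradiction completes the proof of Theorem \ref{main}, subject to the remaining case of Theorem \ref{stable}.

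\section{Categories that are not Frobenius Exact}\label{nonexact}

Suppose that $\Fr$ kills the projectives of $\A$, and let $B$ be a separable algebra in $\st\A$. Then $E=\Fr B$ is a separable algebra in $\A$ itself. We shall prove that $B\cong E$.

Let $\K$ be the thick tensor ideal of $\st\A$ generated by the objects $\Lambda^2P$ with $P$ projective, and let $L$ be its localization. Note that $\Lambda^2P\cong\Omega\Lambda^2P$. Put $\A'=\A\boxtimes\Rep C_2$ and $U=kC_2$. Define thick tensor ideals of $\st\A'$ by
\[ \K_0=\langle\Nm P\rangle,\qquad \K_1=\langle P,\ \Lambda^2P\rangle,\qquad \K_2=\langle\Nm K,\ U\otimes K\rangle,\]
where $P$ runs over the projectives of $\A$, and $K$ over the objects of $\A$ that lie in $\K$. Then $\K_0\subseteq\K_1\cap\K_2$. Let $\T_i$ be the localization away from $\K_i$, and $\T_{12}$ that away from both $\K_1$ and $\K_2$.

If $f:X\to Y$ is a monomorphism with cokernel $K$, then the cokernel of $\Nm f$ is an extension of $\Nm K$ by $U\otimes K\otimes X$. So $\Nm$ induces symmetric monoidal (non-additive) functors $\st\A\to\T_0$ and $(\st\A)/\K\to\T_2$. In particular $\Nm B$ is separable in $\T_0$. Let $\Delta$ be the factor on which $\sigma=1$. It restricts to $B$ in $\st\A$, and $D\Delta=E$.

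\begin{lem}\label{open} We have $\Delta\cong E$ as algebras in $\T_1$. Hence $LB\cong LE$.
\end{lem}
\begin{proof} Let $\eta:\one\to F$ in $\Ind\A$ represent $\one\to L\one$. The object $\Nm P\otimes F$ is injective, because $d$ is exact on it with injective image. So $\Nm B\otimes F$ is already $\K_0$-local, and $d(\Delta\otimes F)$ is a summand of $L\Lambda^2B$. Proposition \ref{weyl} therefore applies to $F$, and likewise to $F\otimes F$. It gives $\psi:E\to\Delta\otimes F\cong E\otimes F$ with $D\psi=1\otimes\eta$. The two maps $E\otimes E\to\Delta\otimes F\otimes F$ that express the multiplicativity of $\psi$ agree after applying $D$, and so agree. Finally, $\eta$ is invertible in $\T_1$.
\end{proof}

There are now two cases. The first is settled by the next lemma, together with Lemmas \ref{open} and \ref{basic}(ii).

\begin{lem} If $\Fr\Lambda^2P=0$ for all projective $P$, then $\Id B\to\Id LB$ is bijective.
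\end{lem}
\begin{proof} The hypothesis implies that $\Fr$ kills $\K$, so $D$ kills $\K_2$. Let $b$ be the functor from $\St\A'$ to the $\infty$-category of representations of $C_2$ in $\St\A$. By Theorem \ref{ramzi}, $b\Delta$ is $B$ with the trivial action, so $\pi^*(b\Delta)=(\pi^*B)[[t]]$. Note also that any $X\in\A'$ is an extension of $dX$ by $\ker d$ with class $c+ti$, where $c$ is the class of the extension in $\A$ and $i$ is the inclusion.

\smallskip\noindent\emph{Step 1: $t$ is nilpotent on $bX$ for $X\in\K_1\cap\K_2$.} It is enough to take $X=\Lambda^2P\otimes N$ with $DN=0$. Then $X$ is the fibre of $c+t$ on $Y=\Lambda^2P\otimes dN$, and $Y\cong\Omega Y$. As $k=\overline{\F}_2$, a power of this isomorphism commutes with $c$. By Fitting's lemma, $Y$ is the sum of a part on which $c$ is invertible and a part on which it is nilpotent. On the first part $b(c+t)$ is invertible. On the second, $t$ is nilpotent on the fibre.

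If $B\in\K$, this shows that $t$ is nilpotent on $\Lambda^2P\otimes B$ with the trivial action. So that object is zero for all $P$, and $B=0$. This proves injectivity.

\smallskip\noindent\emph{Step 2: an idempotent $\epsilon$ of $\Delta$ in $\T_{12}$ that restricts to zero in $LB$ is zero.} The compact object $\epsilon\Delta\oplus\Omega\epsilon\Delta$ is the image of some $X\in\A'$, by the Neeman--Thomason theorem, and the restriction of $X$ to $\A$ lies in $\K$. So $t$ is invertible on $\epsilon\Delta$. After tensoring $X$ with a term $F_\alpha$ of the $\K_2$-localization, we can factor $\epsilon$ as $\one\to X\to\epsilon\Delta$, with the first map defined in $\T_1$.

For this $X$ the class $c$ is invertible modulo $\K$. So in $\T_1$ the object $X$ is the cone of an endomorphism $1+t\theta$ of $N=\ker d$, where $\theta$ comes from $L\St\A$. In $\T_1$ we have $\pi^*N=(\pi^*LN)[t]$, and $1+t\theta$ is injective on this. Hence $\epsilon=\iota\, y(t)$ for a polynomial $y(t)$, where $\iota:N\to\epsilon\Delta$ satisfies $t^{-1}\iota=\iota\theta$. For all large $j$ we can therefore write $t^{-j}\epsilon=\iota y_j$ with $y_j\in\pi^*LN$.

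Since $\epsilon$ is idempotent, $\tau(\epsilon)=\epsilon$. It follows that
\[ (\partial_i\iota)\,y_j=\binom{-j}{i}t^{-i-j}\epsilon.\]
For $0\leq i<n$ and $n$ consecutive values of $j$, the matrix of binomial coefficients is invertible. So a sum of $n$ shifts of $\epsilon$ factors through $N$, for every $n$. By Lemma \ref{pi}, $\epsilon$ is nilpotent, and hence zero.

\smallskip\noindent\emph{Step 3: surjectivity.} Let $f\in\Id LB$. It is the restriction of an idempotent of $\Delta$ in $\T_1$, by Lemma \ref{open}, and of the idempotent $\Nm f$ of $\Delta$ in $\T_2$. These agree in $\T_{12}$ by Step 2. By the Mayer--Vietoris sequence they come from a map $g:\one\to\Nm B\otimes F_\alpha$, where $\one\to F_\alpha$ has cone in $\K_1\cap\K_2$. By Step 1, some $t^nb(g)$ lifts to $b(\Nm B)$, and so gives an element of $(\pi^*B)[[t]]$. Idempotent power series are constant, so its image in $(\pi^*LB)[[t]]$ is $t^nf$. Thus $f$ lifts to the finite-dimensional algebra $\pi^0B$, and hence to an idempotent.
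\end{proof}

For the second case we need the category $\Ver_4$ \cite{beo}. It is $\mathbb Z/2$-graded. Its even part $\Ver_4^+$ is $\Rep\alpha_2$ with the braiding twisted by $1+d\otimes d$. Its odd part consists of the sums of a simple projective object $V$, and $V\otimes V$ is the projective cover of $\one$.

\begin{lem}\label{ver4} If $\Fr\Lambda^2P\neq0$ for some projective $P$, then there is an exact tensor functor $\A\to\Ver_4$.
\end{lem}
\begin{proof} Let the Klein four group $W$ permute the factors of $X^{\otimes4}$ regularly. Say that a $kW$-module \emph{occurs in} $X$ if it is a summand of $\Hom(P',X^{\otimes4})$ for some projective $P'$. A module that occurs in a projective is free over each subgroup of order $2$. If it is indecomposable and not free, it is therefore one of the modules $V_{n,\lambda}$ of dimension $2n$ with $\lambda\notin\PP^1(\F_2)$. For these, $V_{m,\lambda}\otimes V_{n,\lambda}$ is stably $V_{m,\lambda}^{\oplus 2}$ when $m\leq n$ and $n>1$ \cite{conlon}.

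Some $V_{n,\lambda}$ occurs in $P$. For otherwise every $\Hom(P',P^{\otimes4})$ is free over $W$. It is also free over $\langle(12),(34)\rangle$, and hence over $C_2\wr C_2$ by Chouinard's theorem. This gives $\Fr\Lambda^2P=0$.

\smallskip\noindent\emph{The functors.} For $S=V_{n,\lambda}$, let $\Phi:\Rep W\to\V$ be the functor of Proposition \ref{cell}. If $n\leq2$ then $\V=\Ver_4$ \cite{cf}. We check that $\V=\Rep\alpha_2$ if $n\geq3$. By the multiplication rule, $\Phi S$ is the only indecomposable projective, and it has length $2$.

Localize the stable category at $\lambda$. It becomes $1$-periodic, and $\End(\one)$ becomes a discrete valuation ring with uniformizer $x$, say. Then $S_j=V_{j,\lambda}$ is the cone of $x^j$, with maps $u_j:\one\to S_j$ and $v_j:S_j\to\one$. For $j\geq2$ the multiplication rule shows that $x^j=0$ on $S_j$. So $S_j$ has a product $m_j$ with left unit $u_j$, and adding a multiple of $v_j\otimes1$ makes this unit two-sided.

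For $2\leq i\leq j$, two maps $S_j\otimes S_j\to S_i$ that agree on $u_j\otimes1$ and $1\otimes u_j$ differ by $c(v_j\otimes v_j)$ for a unique $c:\one\to S_i$. In particular $m_j+m_j\sigma=c_j(v_j\otimes v_j)$. Take $r:S_n\to S_2$ with $ru_n=u_2$ and $v_2r=x^{n-2}v_n$. Then $rm_n-m_2(r\otimes r)$ is symmetric, so $rc_n=x^{2n-4}c_2=0$. Thus $c_n$ is divisible by $x$, and $\Phi c_n=0$. The projective $\Phi S$ now has a unital commutative product, so $\Fr\Phi S\neq0$, and $\V$ is $\Rep\alpha_2$ or $\Rep C_2$. In the latter case Lemma \ref{newton}, applied to the category generated by $S$, would make $S$ a separable algebra in the stable category. This contradicts Lemma \ref{product}.

As in \cite{cf}, applying $\Phi$ to $X^{\otimes4}$ gives a semilinear tensor functor $\Psi_S:\A\to\A\boxtimes\V$, defined for every $\A$ and commuting with exact tensor functors. Suppose that $S$ occurs in a projective, so that $\Psi_S$ is exact. Let $\B\subseteq\A$ be the smallest tensor subcategory with $\Psi_S\A\subseteq\B\boxtimes\V$. We claim that
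\begin{equation}\label{coeff} \Psi_S\B\subseteq\A\boxtimes\Vect.\end{equation}
By naturality $(\Psi_S\boxtimes1)\Psi_S\cong\Psi_{S'}\Psi_S$, where $S'=V_{n,\lambda^4}$. So it suffices to show that, for $Y\in\A\boxtimes\V$, the object $\Psi_{S'}Y\in\A\boxtimes\V\boxtimes\V$ is trivial in the middle factor. If $\V=\Rep\alpha_2$ or $Y$ is even, then $d$ acts on $Y^{\otimes4}$ as the $W$-transfer of $d\otimes1\otimes1\otimes1$, and so becomes zero. There remains $Y=V$. Here $V^{\otimes4}$ gives a four-dimensional $kS_4$-module, whose support over $W$ is an $S_3$-stable set of irrational points. Such a set is not a single point, so the module becomes zero or simple under $\Phi$, and again $d$ becomes zero. This proves \eqref{coeff}.

\smallskip\noindent\emph{Conclusion.} Suppose that $n\geq3$. Forgetting $\alpha_2$ gives an exact tensor functor $\Theta:\A\to\B$, and if $V_{n,\mu}$ occurs in $X$ then $V_{n,\mu^4}$ occurs in $\Theta X$. As $\lambda$ lies in a finite field, $S$ occurs in an object of $\B$, contrary to \eqref{coeff}. So in no tensor category on which $\Fr$ is inexact does $V_{n,\lambda}$ with $n\geq3$ occur in a projective.

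Hence $\V=\Ver_4$. Let $P''$ be a non-zero projective of $\B$, and suppose that $\Fr P''=0$. Since $\Psi_SP''\neq0$, some $V_{m,\lambda}$ occurs in $P''$. Then $m\leq2$ by the last paragraph, contrary to \eqref{coeff}. So $\Fr$ is exact on $\B$, and Theorem \ref{tann} gives an exact tensor functor $\B\boxtimes\Ver_4\to\Ver_4$. A Frobenius twist of $\Ver_4$ makes the composite with $\Psi_S$ linear.
\end{proof}

\begin{lem}\label{sub} Let $\A$ be finitely generated, with an exact tensor functor to $\Ver_4$. There is an exact tensor functor $\rho:\A\to\A''$ with an exact right adjoint $\rho_*$ such that
\begin{enumerate}
\item[(i)] Theorem \ref{stable} holds for $\A''$;
\item[(ii)] $O=\rho_*\one$ has finite length, and $O\otimes O\to O$ has nilpotent kernel; and
\item[(iii)] $\K$ lies in the thick tensor ideal generated by $O$.
\end{enumerate}
\end{lem}
\begin{proof} By \cite[\S8]{deligne}, $\A$ consists of the representations of an affine group scheme $Q$ of finite type in $\Ver_4$ on which the fundamental group $\Pi$ of $\Ver_4$ acts canonically. In a finitely generated commutative algebra in $\Ver_4$, the odd part and the image of $d$ generate a nilpotent ideal, and the algebra is finite over the ordinary algebra generated by the squares of the even generators. So $Q_{\rm red}$ is an ordinary group scheme, and it commutes with the image of $\Pi$. Let $H$ be the subgroup that they generate. Let $\rho$ be restriction to $H$, so that $\A''$ is a tensor subcategory of $\Rep Q_{\rm red}\boxtimes\Ver_4$.

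The ideal $I$ of $H$ is nilpotent, and each $I^j/I^{j+1}$ is a finitely generated Hopf module for $H$, and so is cofree. Hence $\rho_*$ is exact, and $O$ has finite length and becomes a local algebra with residue $\one$ in $\Ver_4$. This gives (ii), and shows that $\rho$ preserves projectives.

As a monoidal category, the even part of $\A''$ is the representation category of a quotient of $Q_{\rm red}\times\alpha_2$. The factor $\alpha_2$ survives, since $\Fr$ is not exact. There are projectives, so the image of $Q_{\rm red}^0$ is a torus, which cannot contain $\alpha_2$. Thus $\A''$ contains $\Ver_4^+$. The grading is a derivation, so every separable algebra in $\st\A''$ is even. Proposition \ref{weyl} now gives (i).

The powers of the kernel in (ii) filter $\Nm O$ by $O$-modules with $O$-linear actions of $\sigma$. After tensoring with $\Nm P$, the map $d$ is exact on each layer, so $\Lambda^2(O\otimes P)$ is filtered by $O$-modules. An $O$-module $M$ is a summand of $O\otimes M$, and $P$ is a summand of $O\otimes P$. This gives (iii).
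\end{proof}

We now finish the second case. Let $L$ and $(-)^\wedge$ denote localization and completion for this algebra $O$. By Lemmas \ref{open} and \ref{sub}(iii) we still have $LB\cong LE$. By Lemmas \ref{basic}(i) and \ref{sub}(ii) we have $\Id B^\wedge=\Id\rho B$. In the same way, by faithfully flat descent, $\rho$ is bijective on the idempotents of any commutative algebra in $\A$ itself.

We claim that $\Id LR\to\Id L(R^\wedge)$ is bijective for every separable algebra $R\in\A$. We may assume that $R$ is connected. Then $\rho R$ is connected, and so simple as a module over itself, and it is not projective by Lemma \ref{basic}(iii). An idempotent of $LR$ with image zero glues with $0\in\Id R^\wedge$ to give an idempotent of $R$, and so is zero.

Given $\epsilon\in\Id L(R^\wedge)$, glue $(LR)^2$ to $(R^\wedge)^2$ along the automorphism that swaps the two factors over $\epsilon$. Call the resulting commutative $R$-algebra $R'$. In characteristic $2$ the swap is the identity modulo the diagonal, so the cone of $R\to R'$ is $R$. Thus $R'$ is represented by a self-extension of the $R$-module $R$ in $\A$, and this extension splits under $\rho$. It follows that no non-zero $R$-linear map between tensor powers of $R'$ over $R$ factors through a projective. So $R'$ is a commutative algebra in $\A$, with $\rho R'\cong\rho R\times\rho R$. The idempotent $(0,1)$ descends to $R'$, and its first coordinate in $(LR)^2$ maps to $\epsilon$. The claim is proved.

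Since $L(B^\wedge)=LB\otimes\one^\wedge$ and $LB\cong LE$, the map $\Id LB\to\Id L(B^\wedge)$ is bijective. The pullback square for $B$ then shows that $\Id B=\Id B^\wedge=\Id\rho B$. This holds for every separable $B$, so $\rho$ is fully faithful on separable algebras, by Lemma \ref{basic}(ii). By Lemma \ref{sub}(i), $\rho B$ comes from a separable algebra in $\A''$. Hence Lemma \ref{basic}(iii) gives $\rho B\cong\Fr\rho B\cong\rho E$. Therefore $B\cong E$. This proves Theorem \ref{stable}, and with it Theorems \ref{main} and \ref{perm}.

\end{document}
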